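\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{procedure}{Procedure}
\newtheorem{example}{Example}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GF}{\mathbb{F}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\NS}{\mathrm{NSPACE}(\lg^{2}N)}
\newcommand{\QP}{\mathrm{DTIME}(N^{O(\lg N)})}
\newcommand{\by}[1]{\xrightarrow{#1}}

\begin{document}

\title{The Exact Complexity of Containment\\ for $\omega$-Automata of Bounded Ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An automaton is $d$-ambiguous if no word has more than $d$ accepting runs. Stearns and Hunt proved in 1985 that, on finite words and for fixed $d$, containment for such automata is decidable in polynomial time, without complementation. On infinite words the complexity has remained open, even for $d=1$. We show that for every fixed $d\ge1$, containment, equivalence and universality of $d$-ambiguous B\"uchi and parity automata are complete for $\NS$, where $N$ is the input size. For visibly pushdown B\"uchi automata the same problems are complete for $\QP$. Their time complexity is therefore $N^{\Theta(\lg N)}$, with no complexity assumption. For all acceptance conditions, including Streett and Rabin conditions with any number of pairs, a failed containment has a counterexample of quasi-polynomial length, and this bound is tight.
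\end{abstract}

\section{Introduction}

Checking a reactive system against a specification amounts to deciding whether $L(\B)\subseteq L(\A)$ for two automata on infinite words. The standard method complements $\A$, and this application has driven the study of complementation. Its cost is now well understood. Cai and Zhang~\cite{CZ11a,CZ11b} showed that it is $2^{\Theta(n\lg n)}$ for parity automata with $n$ states and reaches $2^{\Theta(n^{2}\lg n)}$ for Streett automata. Containment itself is PSPACE-complete already for B\"uchi automata~\cite{SVW87}. A large improvement must therefore come from restricting the nondeterminism of $\A$.

On finite words, the classical restriction is to bound the number of accepting runs by a constant $d$. Containment then becomes polynomial~\cite{SH85}, although complementation does not~\cite{Ras18}. The restriction is just as natural on infinite words, where unambiguous B\"uchi automata (the case $d=1$) recognize all $\omega$-regular languages~\cite{Arn83} and arise from standard translations of temporal logic. This paper determines how much it saves.

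\paragraph{Related Work.}
Seidl~\cite{Sei90} extended the polynomial equivalence test of Stearns and Hunt to finite trees. On infinite words, polynomial algorithms are known for two kinds of special case. Bousquet and L\"oding~\cite{BL10} treat strongly unambiguous B\"uchi automata, and Isaak and L\"oding~\cite{IL12} treat unambiguous automata with simple acceptance conditions. Baier, Kiefer, Klein, M\"uller and Worrell~\cite{BKK23} decide in polynomial time whether an unambiguous B\"uchi automaton accepts almost every word. Whether it accepts every word is a different matter. The complexity of that question, and of equivalence and containment, is still recorded as a long-standing open problem in~\cite{BKS26}.

\paragraph{Anchor-based Containment.}
Our upper bounds rest on a structural fact. To describe the period of a counterexample, it is enough to name $O(\lg n)$ states, called \emph{anchors}, at which the period must loop. Anchors are chosen by an argument in the spirit of Yannakakis's protocol for clique versus independent set~\cite{Yan91}. We combine it with the run counting of~\cite{SH85} and the spectral analysis of~\cite{BKK23,KM21}.

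Our lower bounds use an unambiguous automaton with $2^{O(r)}$ states that detects whether two strings of about $r^{2}$ bits differ infinitely often. It compares the rows of an $r\times r$ array by the positions of their first nonzero probes. This comparison is adapted from Pabbaraju's optimal unambiguous DNFs~\cite{Pab26}, where it makes the terms disjoint. For universality the cases must also be exhaustive, and we achieve this with the B\"uchi condition.

\paragraph{Our Results.}
Let $\A$ be $d$-ambiguous for a fixed $d\ge1$. The ambiguity of $\B$ is unrestricted.
\begin{enumerate}
\item For B\"uchi, generalized B\"uchi and parity automata, containment is $\NS$-complete (Theorem~\ref{thm:complete}). It is solvable in time $N^{O(\lg N)}$, and the exponential time hypothesis excludes time $N^{o(\lg N)}$.
\item For visibly pushdown B\"uchi automata, containment is $\QP$-complete (Theorem~\ref{thm:vpa}). Thus it takes quasi-polynomial time and is provably outside P. Without the ambiguity bound it is EXPTIME-complete~\cite{AM04}.
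\item For arbitrary acceptance conditions, a failed containment has a counterexample $uv^{\omega}$ with $|uv|\le m^{2}n^{O(\lg n)}$, where $\A$ and $\B$ have $n$ and $m$ states (Theorem~\ref{thm:short}). The number of Streett or Rabin pairs plays no role, and the exponent is optimal up to a constant factor (Theorem~\ref{thm:tight}).
\end{enumerate}
All lower bounds hold already for universality with $d=1$. Figure~\ref{fig:summary} gives a summary.

\begin{figure}[ht]
\centering
\begin{tabular}{|l||l|l|}
\hline
Type & Unrestricted & Fixed ambiguity (this paper)\\ \hline
B\"uchi, generalized B\"uchi, parity & PSPACE-complete & $\NS$-complete\\ \hline
Streett, Rabin & PSPACE-complete & $\NS$-hard,\\
 & & in $\mathrm{coNTIME}(N^{O(\lg N)})$\\ \hline
Visibly pushdown B\"uchi & EXPTIME-complete & $\QP$-complete\\ \hline
\end{tabular}
\caption{The complexity of containment, equivalence and universality.}
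\label{fig:summary}
\end{figure}

\paragraph{Paper Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:anchors} develops anchors, and Section~\ref{sec:complexity} derives the upper bounds. Section~\ref{sec:lower} gives the matching lower bounds. Section~\ref{sec:vpa} treats visibly pushdown automata, and Section~\ref{sec:conclusion} lists what remains open. The proofs are in the appendix.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Automata and Runs.}
An automaton is a tuple $\A=(\Sigma,Q,Q_{0},\Delta,\F)$, where $\F\subseteq2^{Q}$ is the family of \emph{accepting sets}. A run is accepting if the set of states it visits infinitely often belongs to $\F$. B\"uchi, generalized B\"uchi, parity, Streett and Rabin conditions are ways of presenting $\F$. In a B\"uchi automaton, $\F$ consists of the sets that meet a given $F\subseteq Q$.

We write $p\by{f}q$ if some path from $p$ to $q$ is labeled by the word $f$. The \emph{trace} of a path is the set of its states, endpoints included. An \emph{$f$-loop} at $p$ is a path from $p$ to $p$ labeled $f$. The set of states reached from $Q_{0}$ on $u$ is $\Delta(u)$.

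The automaton is \emph{$d$-ambiguous} if every $\omega$-word has at most $d$ accepting runs from $Q_{0}$. Throughout, $\A$ is $d$-ambiguous with at most $n$ states, where $n\ge2$, and $\B$ is any automaton with $m$ states. The components of $\B$ carry the subscript $\B$. \emph{Containment} asks whether $L(\B)\subseteq L(\A)$, and \emph{universality} asks whether $L(\A)=\Sigma^{\omega}$. In the \emph{equivalence} problem both automata are $d$-ambiguous.

We assume that $\A$ is \emph{trim}: every state is reachable and accepts some word. Deleting the other states changes no accepting run.

\begin{lemma}\label{lem:basic}
Let $f$ be a nonempty word.
(a) Between any two states of $\A$ there are at most $d$ paths labeled $f$.
(b) Each state has at most one $f$-loop.
(c) If $p\ne q$ both have $f$-loops, then $p\by{f}q$ fails.
\end{lemma}

\paragraph{Complexity Classes.}
The input size is $N$, and all reductions use logarithmic space. We use the following facts.
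\begin{itemize}
\item $\NS$ is closed under complement~\cite{Imm88,Sze88}. Hence a computation in this class may call subroutines from the class on arguments of $O(\lg^{2}N)$ bits.
\item Powers, determinants and ranks of integer matrices are computable in $\mathrm{NC}^{2}$, and so in deterministic space $O(\lg^{2}N)$~\cite{Coo85,Mul87}. Exponents are given in unary.
\item Alternating space $O(\lg^{2}N)$ equals $\QP$~\cite{CKS81}.
\end{itemize}
The exponential time hypothesis (ETH) implies that 3-SAT with $\nu$ variables is not solvable in time $2^{o(\nu)}$~\cite{IP01}.

\paragraph{Nonnegative Matrices.}
The spectral radius of $P$ is $\rho(P)$. By Perron--Frobenius theory, $\rho(P)$ is an eigenvalue of a nonnegative matrix $P$. If $P$ is irreducible, this eigenvalue has a positive eigenvector, and decreasing an entry of $P$ to a smaller nonnegative value strictly decreases $\rho(P)$.

We also use a theorem of Kiefer and Mascle~\cite[Theorem~1]{KM21}. If a finite set of $n\times n$ nonnegative integer matrices has joint spectral radius at most $1$, and some product of them is zero, then some product of at most $n^{5}$ of them is zero. The hypothesis on the radius holds whenever the entries of all products are bounded.

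\section{Anchor-based Containment}
\label{sec:anchors}

The counterexamples to a containment may be very rare. We look for a small list of constraints under which a generic period yields one.

\begin{definition}[Frame]
A \emph{frame} $\tau$ consists of a state $b$ of $\B$, a set $J_{b}\subseteq Q_{\B}$, and a list of \emph{anchors} $(p,J)$ with $p\in Q$ and $J\subseteq Q$. Let $M_{\tau}$ be the set of nonempty words $f$ such that $\B$ has an $f$-loop at $b$ with trace inside $J_{b}$ and, for each anchor $(p,J)$, $\A$ has an $f$-loop at $p$ with trace inside $J$.
\begin{enumerate}
\item The frame is \emph{exact} if $J_{b}$ is accepting and is the trace of an $f$-loop at $b$ for some $f\in M_{\tau}$.
\item For B\"uchi automata $\A$ and $\B$, the frame is \emph{plain} if $J_{b}=Q_{\B}$, every $J$ is $Q$ or $Q\setminus F$, and some $f\in M_{\tau}$ labels a loop at $b$ that visits $F_{\B}$.
\end{enumerate}
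\end{definition}

The set $M_{\tau}$ is closed under concatenation. We replace it by a few representatives.

\begin{definition}[Sample]\label{def:sample}
A \emph{sample} of $\tau$ is a finite nonempty list $\Gamma$ of words of $M_{\tau}$ with two properties.
\begin{enumerate}
\item For all $s,t,q\in Q$, if some word of $M_{\tau}$ labels a path from $s$ to $q$ through $t$, then so does some word of $\Gamma$.
\item If $v$ is a product of words of $\Gamma$ that uses all of them, then $\B$ accepts $v^{\omega}$ from $b$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sample}
An exact or plain frame with $a$ anchors has a sample of at most $n^{3}+m$ words, each of length at most $2mn^{a+1}$.
\end{lemma}

\begin{definition}[Sample Graph]
The \emph{sample graph} of $\Gamma$ has vertex set $Q$. For each $f$ in $\Gamma$ and each path of $\A$ labeled $f$, it has one edge with the endpoints, label and trace of that path. Let $P(s,q)$ be the number of edges from $s$ to $q$, divided by $|\Gamma|$. Let $P_{C}$ be the restriction of $P$ to $C\subseteq Q$.

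A \emph{component} is a strongly connected component that contains an edge. A component $C$ is \emph{recurrent} if $\rho(P_{C})=1$. It is \emph{accepting} if the union of the traces of its edges belongs to $\F$. The set $\Good(\Gamma)$ consists of the states from which a recurrent accepting component is reachable in the sample graph.
\end{definition}

By Lemma~\ref{lem:basic}(a), the entries of all powers of $P$ are at most $d$. Hence $\rho(P_{C})\le1$ for every $C$.

\begin{example}
Let $\A$ have initial states $p$ and $q$, with $F=\{q\}$ and transitions $p\by{0}p$, $p\by{1}p$, $p\by{1}q$ and $q\by{0}q$. It unambiguously accepts the words with finitely many $1$s. Let $\B$ be the universal one-state automaton. The frame without anchors has the sample $\Gamma=(0,1)$. The component $\{p\}$ is recurrent but not accepting. The component $\{q\}$ is accepting but has spectral radius $1/2$. So $\Good(\Gamma)=\emptyset$, and $(01)^{\omega}$ is rejected from every state.
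\end{example}

\begin{lemma}\label{lem:generic}
Let $\Gamma$ be a sample.
(a) No path of the sample graph joins two distinct recurrent components.
(b) There is a product $v$ of at most $3dn^{7}|\Gamma|$ words of $\Gamma$, using all of them, such that $\A$ accepts $v^{\omega}$ only from states of $\Good(\Gamma)$.
\end{lemma}

Consequently, any prefix $u$ with $b\in\Delta_{\B}(u)$ and $\Delta(u)\cap\Good(\Gamma)=\emptyset$ gives a counterexample $uv^{\omega}$. The main structural result is the converse, with only logarithmically many anchors. They are selected by the next lemma.

\begin{lemma}[Selection]\label{lem:select}
Let $V$ be finite, and let $\Omega:2^{V}\to2^{V}$ satisfy:
\begin{enumerate}
\item[(i)] $T\subseteq T'$ implies $\Omega(T')\subseteq\Omega(T)$;
\item[(ii)] $\Omega(T)\cap T=\emptyset$ for all $T$;
\item[(iii)] no set $D$ of size $d+1$ has $q\in\Omega(D\setminus\{q\})$ for all $q\in D$.
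\end{enumerate}
Then, starting from $T=\emptyset$ and repeatedly adding an element of $\Omega(T)$ to $T$, one can reach $\Omega(T)=\emptyset$ in $O(d^{3}\lg(|V|+2))$ steps.
\end{lemma}

In our two applications, $\Omega(T)$ lists the ways in which $\A$ could still accept when the input respects the anchors $T$. A violation of (iii) would combine $d+1$ of these ways on a single word.

\begin{lemma}[Anchor Lemma]\label{lem:anchor}
If $L(\B)\not\subseteq L(\A)$, there is an exact frame $\tau$ with $O(d^{3}\lg n)$ anchors such that, for every sample $\Gamma$ of $\tau$, some word $u$ satisfies
\[
b\in\Delta_{\B}(u)\qquad\text{and}\qquad\Delta(u)\cap\Good(\Gamma)=\emptyset .
\]
For B\"uchi automata there is also a plain frame with these properties.
\end{lemma}

\section{Complexity}
\label{sec:complexity}

\paragraph{Bounding the Prefix.}
Let $x_{u}(q)$ be the number of paths of $\A$ from $Q_{0}$ to $q$ labeled $u$. For $b\in Q_{\B}$ and $S\subseteq Q$, let $\Test(b,S)$ be the following statement.
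\begin{quote}
There is a rational polynomial $\pi$ of degree at most $d$ in the variables $x(q)$, $q\in S$, with constant term $0$, such that $\pi(x_{u})=1$ whenever $b\in\Delta_{\B}(u)$.
\end{quote}
The test fails if some $u$ with $b\in\Delta_{\B}(u)$ has $\Delta(u)\cap S=\emptyset$.

\begin{lemma}\label{lem:linear}
Let $w$ be an $\omega$-word that $\A$ accepts only from states of $S$.
\begin{enumerate}
\item[(a)] If $uw\in L(\A)$ whenever $b\in\Delta_{\B}(u)$, then $\Test(b,S)$ holds.
\item[(b)] If some $u$ has $b\in\Delta_{\B}(u)$ and $uw\notin L(\A)$, then some such $u$ has $|u|\le m(n+1)^{d}$.
\item[(c)] For fixed $d$, $\Test$ is decidable in deterministic space $O(\lg^{2}N)$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Short Counterexamples]\label{thm:short}
Let $\A$ and $\B$ have arbitrary acceptance conditions, and let $d\ge1$ be arbitrary. If $L(\B)\not\subseteq L(\A)$, then $L(\B)\setminus L(\A)$ contains a word $uv^{\omega}$ with
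\[
|u|\le m(n+1)^{d}\qquad\text{and}\qquad|v|\le m^{2}n^{O(d^{3}\lg n)} .
\]
In particular, for fixed $d$, containment for Streett and Rabin automata is in $\mathrm{coNTIME}(N^{O(\lg N)})$.
\end{theorem}

\paragraph{Bounding the Space.}
A plain frame with $O(\lg n)$ anchors occupies $O(\lg^{2}N)$ bits, so we can try all of them.

\begin{procedure}[Containment]\label{pro:main}
Input: B\"uchi automata $\A$ and $\B$. For each plain frame $\tau$ with at most as many anchors as Lemma~\ref{lem:anchor} allows:
\begin{enumerate}
\item take a sample $\Gamma$ as in Lemma~\ref{lem:sample}, and determine $\Good(\Gamma)$;
\item if $\Test(b,\Good(\Gamma))$ fails, answer ``not contained''.
\end{enumerate}
If no test fails, answer ``contained''.
\end{procedure}

The words of $\Gamma$ may have quasi-polynomial length, but they are found by graph reachability alone. All the linear algebra takes place on matrices of polynomial size. This separation gives the space bound.

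\begin{lemma}\label{lem:upper}
Procedure~\ref{pro:main} is correct. For fixed $d$, containment for B\"uchi, generalized B\"uchi and parity automata is in $\NS$.
\end{lemma}

\section{Lower Bounds}
\label{sec:lower}

To reduce a computation to non-universality, an automaton must accept every incorrect encoding of it. The usual construction guesses an error, and so has one accepting run per error. We instead give each word with infinitely many errors exactly one accepting run.

\paragraph{Probes.}
Fix $r\ge2$. We need $r$ sequences of linear forms such that every nonzero vector is detected, on average over the sequences, after a constant number of probes.

\begin{lemma}\label{lem:probes}
One can compute in space $O(r)$ linear forms $\lambda_{h,i}:\GF_{2}^{r}\to\GF_{2}$, for $1\le h\le r$ and $1\le i\le8r$, such that for every $a\ne0$ the numbers $\ell_{h}(a)=\min\{i\mid\lambda_{h,i}(a)=1\}$ exist and satisfy $\sum_{h}\ell_{h}(a)\le9r$.
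\end{lemma}

\paragraph{Electing a Row.}
Let $\varphi^{0},\varphi^{1},\ldots$ be $r\times r$ matrices over $\GF_{2}$, and let $\varphi_{g}^{t}$ be row $g$ of $\varphi^{t}$. Row $g$ is \emph{active} if $\varphi^{t}_{g}\ne0$ for infinitely many $t$. Let $a_{g}^{t}$ be its last nonzero value before time $t$, or a fixed nonzero vector if there is none.

\begin{definition}[Arrows and Claims]
For $g\ne h$, row $g$ \emph{sees} row $h$ at time $t$ if $\lambda_{g,i}(\varphi_{h}^{t})=1$ for some $i\le\ell_{h}(a_{g}^{t})$. We write $g\to h$ if this happens infinitely often. A row is \emph{blocked} if it has an arrow to a row of smaller index.

A \emph{claim} is a pair $(g,S)$ with $1\le g\le r$ and $S\subseteq\{g+1,\ldots,r\}$. It is \emph{true} if $g$ is active, $S=\{h\mid g\to h\}$, and every row in $S$ is blocked.
\end{definition}

\begin{lemma}\label{lem:leader}
If some row is active, exactly one claim is true. Otherwise no claim is true.
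\end{lemma}

\begin{example}
Suppose the active rows are $1$, $2$ and $4$, and the arrows among them are $1\to2$, $2\to4$ and $4\to1$. Of these rows only $4$ is blocked. The claim $(1,\{2\})$ is false, and $(2,\{4\})$ is true.
\end{example}

By Lemma~\ref{lem:probes}, everything that one row sees at one time is determined by $9r$ probes. To check a claim $(g,S)$, only row $g$ must be watched at all times. Being blocked is a B\"uchi property, so the rows of $S$ can be watched one after another.

\paragraph{Checking Paths.}
Let $\ell=r^{2}-1$. A \emph{block} is a binary word $x_{1}y_{1}\cdots x_{\ell}y_{\ell}$, read as a pair $(x,y)$. A deterministic finite automaton $\D$ defines a graph on $\{0,1\}^{\ell}$ whose edges are the blocks it accepts. Every binary $\omega$-word splits into blocks $(x^{t},y^{t})$. We call it \emph{eventually a path} if, for all large $t$, block $t$ is an edge and $y^{t}=x^{t+1}$.

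\begin{lemma}\label{lem:paths}
Given $r$ and $\D$, one can construct in space $O(r+\lg|\D|)$ an unambiguous B\"uchi automaton with $|\D|\,2^{O(r)}$ states that accepts exactly the binary words that are not eventually a path.
\end{lemma}

\begin{theorem}[Completeness]\label{thm:complete}
For every fixed $d\ge1$, containment, equivalence and universality of $d$-ambiguous B\"uchi, generalized B\"uchi and parity automata are $\NS$-complete. Hardness holds for universality of unambiguous B\"uchi automata over two letters.
\end{theorem}

By the nondeterministic space hierarchy theorem, these problems are not in $\mathrm{NSPACE}(o(\lg^{2}N))$. The bounds on time and on counterexample length are tight as well.

\begin{theorem}[Time and Length]\label{thm:tight}
(a) Under ETH, universality of unambiguous B\"uchi automata is not decidable in time $N^{o(\lg N)}$.
(b) For infinitely many $n$, there is a non-universal unambiguous B\"uchi automaton with at most $n$ states and two letters such that every rejected word $uv^{\omega}$ has $|v|\ge n^{\Omega(\lg n)}$.
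\end{theorem}

\section{Visibly Pushdown Containment}
\label{sec:vpa}

Visibly pushdown automata~\cite{AM04} specify the behavior of recursive programs. Their alphabet is divided into calls, returns and internal letters. A call pushes one stack symbol. A return pops one symbol or observes that the stack is empty. An internal letter neither reads nor changes the stack. Runs start with the empty stack, and acceptance is a B\"uchi condition on states.

The Anchor Lemma does not depend on the size of the alphabet, so we may treat a complete procedure call as a single letter. In the other direction, a stack lets Lemma~\ref{lem:paths} check the traversal of a computation tree, as in Cook's theorem on auxiliary pushdown machines~\cite{Coo71}. The two bounds again meet.

\begin{theorem}[Quasi-polynomial Completeness]\label{thm:vpa}
For every fixed $d\ge1$, containment, equivalence and universality of $d$-ambiguous visibly pushdown B\"uchi automata are $\QP$-complete. In particular, there is an $\varepsilon>0$ such that no deterministic algorithm decides any of them in time $O(N^{\varepsilon\lg N})$.
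\end{theorem}

\section{Concluding Remarks}
\label{sec:conclusion}

On infinite words, bounded ambiguity makes containment quasi-polynomial. The period of a counterexample has a description of $O(\lg^{2}N)$ bits, and an unambiguous automaton can enforce computations that use this much memory. The complexity class is the same for every fixed $d$, and the same for parity as for B\"uchi acceptance.

We have not determined the exact complexity for Streett and Rabin automata. By Theorem~\ref{thm:short}, their containment problem for fixed $d$ is not PSPACE-hard unless $\mathrm{PSPACE}\subseteq\mathrm{NTIME}(N^{O(\lg N)})$. However, the anchors of an exact frame carry arbitrary sets of states, which Procedure~\ref{pro:main} cannot afford to enumerate. In particular, we do not know whether containment for unambiguous Streett automata has a deterministic quasi-polynomial algorithm. The corresponding question for infinite trees also remains.

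\appendix
\section{Proofs}

\subsection{Anchors}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Since $\A$ is trim, distinct paths with the same label and endpoints extend to distinct accepting runs on one word. This proves (a). Two $f$-loops at one state would give $2^{j}$ loops labeled $f^{j}$. A failure of (c) would give $j$ paths from $p$ to $q$ labeled $f^{j}$. For large $j$, both contradict (a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Form the product of $\B$, restricted to $J_{b}$, with one copy of $\A$ restricted to $J$ for each anchor $(p,J)$. Then $M_{\tau}$ is the set of labels of nonempty loops at one vertex of this product.

For a triple $(s,t,q)$, add another copy of $\A$ and a bit recording a visit to $t$. The resulting graph has at most $2mn^{a+1}$ vertices. If the triple has a witness in $M_{\tau}$, a shortest nonempty path in this graph provides one. Put its label in $\Gamma$. In the same way, for each $t\in J_{b}$, add a word of $M_{\tau}$ that labels a loop at $b$ inside $J_{b}$ and through $t$, if there is one.

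Let $v$ use all words of $\Gamma$. On each factor of $v^{\omega}$, the automaton $\B$ can loop at $b$ inside $J_{b}$. If $\tau$ is exact, these loops can be chosen to visit all of $J_{b}$ infinitely often. If $\tau$ is plain, they can be chosen to visit $F_{\B}$ infinitely often. In both cases the run is accepting.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
(a) Suppose a path joins recurrent components $C\ne C'$. Take a shortest one, say from $s\in C$ to $s'\in C'$ and of length $j_{0}$. For $0<z<1$, put $F_{C}(z)=\sum_{j}z^{j}P_{C}^{j}(s,s)$, and define $F_{C'}$ likewise at $s'$.

Rescaling by a positive eigenvector turns $P_{C}$ into an irreducible stochastic matrix, without changing the diagonals of its powers. Hence $(1-z)F_{C}(z)$ tends to a positive stationary probability as $z\to1$. The same holds for $C'$. Counting the paths that loop at $s$, follow the chosen path, and then loop at $s'$ gives
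\[
\frac{d}{1-z}\ \ge\ \sum_{j}z^{j}P^{j}(s,s')\ \ge\ \Bigl(\frac{z}{|\Gamma|}\Bigr)^{j_{0}}F_{C}(z)F_{C'}(z).
\]
The right side has order $(1-z)^{-2}$, a contradiction.

(b) Call a nonempty sequence of words of $\Gamma$ \emph{killing} for a subgraph if it labels no path in that subgraph. Let $P'$ be the matrix of a subgraph, normalized like $P$. The sum of the entries of $(P')^{j}$ is the average number of paths labeled by a sequence of length $j$. If $\rho(P')<1$, this sum is eventually below $1$, so a killing sequence exists. By Lemma~\ref{lem:basic}(a) and~\cite{KM21}, there is then one of length at most $n^{5}$.

This applies to each non-recurrent component, and to each recurrent component with any one edge deleted. There are at most $n$ components and at most $dn^{2}|\Gamma|$ edges. Let $v$ be the product of killing sequences for all these subgraphs, followed by all words of $\Gamma$.

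A run on $v^{\omega}$ is an infinite path in the sample graph, so it eventually stays in one component $C$. By the choice of $v$, the component $C$ is recurrent, and the run uses each of its edges infinitely often. If the run is accepting, then $C$ is accepting, and the run starts in $\Good(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Let $\epsilon=(d+1)^{-2}$, and suppose $W=\Omega(T)$ is nonempty. We show that at most $d$ further steps lead to a set $T'$ with $|\Omega(T')|\le(1-\epsilon)|W|$. Repeating this $O(\epsilon^{-1}\lg(|V|+2))$ times proves the lemma.

Suppose there is no such $T'$. Draw $q_{0},\ldots,q_{d}$ independently and uniformly from $W$. Fix $i$, and list the drawn elements with $q_{i}$ last. Call an entry \emph{legal} if it lies in $\Omega(T\cup Z)$, where $Z$ is the set of earlier entries. The first entry is legal. Given that the earlier entries are legal, each later entry is legal with probability greater than $1-\epsilon$, by (i) and our assumption. Therefore
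\[
\Pr\bigl[\,q_{i}\notin\Omega(T\cup\{q_{j}\mid j\ne i\})\,\bigr]\le d\epsilon .
\]
Since $(d+1)d\epsilon<1$, some outcome avoids these events for all $i$. Its elements are distinct by (ii), and by (i) they form a set that violates (iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anchor}]
We treat exact and plain frames together.

\emph{Step 1: an idempotent counterexample.}
The nonempty $\omega$-regular language $L(\B)\setminus L(\A)$ contains a word $u_{0}e^{\omega}$. Lengthen $u_{0}$ and replace $e$ by a power, so that some $b\in\Delta_{\B}(u_{0})$ has an $e$-loop with an accepting trace. Let $J_{b}$ be this trace in the exact case, and $Q_{\B}$ in the plain case. After taking a further power, the relation $\by{e}$ on $Q$ equals $\by{ee}$.

Let $E=\{p\in Q\mid p\by{e}p\}$. For $p\in E$, let $I_{p}$ be the trace of the unique $e$-loop at $p$. A path labeled $e^{n+2}$ repeats a state at two inner boundaries between copies of $e$. Hence
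\begin{equation}\label{eq:split}
s\by{e}q\quad\text{implies}\quad s\by{e}p\by{e}q\ \text{ for some }p\in E .
\end{equation}
Put $X=\Delta(u_{0}e)\cap E$ and $Y=\{p\in E\mid I_{p}\in\F\}$. These sets are disjoint, because $\A$ rejects $u_{0}e^{\omega}$.

\emph{Step 2: anchors that keep $Y$ unreachable.}
For $G\subseteq X\times Y$, let $\Omega_{1}(G)$ be the set of pairs $(p,q)\in X\times Y$ such that $p\by{f}q$ for some nonempty $f$ that loops at every state occurring in $G$.

Condition (i) of Lemma~\ref{lem:select} is immediate, and (ii) follows from Lemma~\ref{lem:basic}(c). Suppose distinct pairs $(p_{0},q_{0}),\ldots,(p_{d},q_{d})$ violate (iii), with witnesses $f_{0},\ldots,f_{d}$. For each $i$, the word $u_{0}ef_{0}\cdots f_{d}e^{\omega}$ then has an accepting run that reaches $p_{i}$ on $u_{0}e$, loops there until $f_{i}$, moves to $q_{i}$ on $f_{i}$, and loops at $q_{i}$ afterwards. These $d+1$ runs are distinct, which is impossible.

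So some $G$ of size $O(d^{3}\lg n)$ has $\Omega_{1}(G)=\emptyset$. Take the anchor $(p,Q)$ for each state $p$ occurring in $G$. Let $M_{0}$ be the set of words defined by these anchors and by $(b,J_{b})$. Then $e\in M_{0}$. Put $U=u_{0}eM_{0}$, so that $UM_{0}\subseteq U$. Every $u\in U$ satisfies
\begin{equation}\label{eq:U}
b\in\Delta_{\B}(u)\qquad\text{and}\qquad\Delta(u)\cap Y=\emptyset .
\end{equation}
For the second assertion, suppose $q\in\Delta(u_{0}ef)\cap Y$ with $f\in M_{0}$. By~\eqref{eq:split}, some $p\in X$ has $p\by{ef}q$. This puts $(p,q)$ in $\Omega_{1}(G)$, a contradiction.

\emph{Step 3: anchors that exclude new accepting loops.}
For $p\in E\setminus Y$, let $J_{p}=I_{p}$ in the exact case and $J_{p}=Q\setminus F$ in the plain case. In both cases $I_{p}\subseteq J_{p}$, and
\begin{equation}\label{eq:neutral}
\text{if } I_{p}\subseteq S \text{ and } S'\subseteq J_{p},\text{ then}\quad S\in\F\iff S\cup S'\in\F .
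\end{equation}
For $T\subseteq E\setminus Y$, let $M(T)$ consist of the words of $M_{0}$ that loop at each $p\in T$ inside $J_{p}$. It contains $e$. Let $\Omega_{2}(T)$ be the set of $q\in E\setminus Y$ such that
\begin{itemize}
\item $T\cup\{q\}\subseteq\Delta(u)$ for some $u\in U$, and
\item some $f\in M(T)$ labels a loop at $q$ whose trace is accepting and contains $I_{q}$.
\end{itemize}
Again (i) is immediate. For (ii), let $q\in T$ and $f\in M(T)$. The unique $f$-loop at $q$ has its trace inside $J_{q}$. If this trace contains $I_{q}$, it is not accepting, by~\eqref{eq:neutral} and $I_{q}\notin\F$.

Suppose $q_{0},\ldots,q_{d}$ violate (iii), with witnesses $f_{0},\ldots,f_{d}$. All these states lie in one set $\Delta(u)$. At $q_{i}$, the $f_{i}$-loop has an accepting trace containing $I_{q_{i}}$, and the other $f_{j}$ loop inside $J_{q_{i}}$. By~\eqref{eq:neutral}, each $q_{i}$ accepts $(f_{0}\cdots f_{d})^{\omega}$. This again gives $d+1$ accepting runs on one word.

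Lemma~\ref{lem:select} now yields a set $T$ of size $O(d^{3}\lg n)$ with $\Omega_{2}(T)=\emptyset$. There is a $u_{1}\in U$ with $T\subseteq\Delta(u_{1})$: either $T$ is empty, or the last step of the selection provides one. Add the anchors $(p,J_{p})$ for $p\in T$. The resulting frame $\tau$ has $M_{\tau}=M(T)$, and $e$ witnesses that it is exact or plain, as required.

\emph{Step 4: the prefix.}
Let $\Gamma$ be any sample of $\tau$, and write $\Good$ for $\Good(\Gamma)$. Let $R$ be the union of the recurrent accepting components, and let $Z=\Good\setminus R$. Lemma~\ref{lem:generic}(a) has two consequences. First, a path from $R$ to $\Good$ stays in one component. Hence every path that ends in $Z$ lies entirely in $Z$. Second, $Z$ contains no recurrent component, so $\rho(P_{Z})<1$.

Let $w$ be the product of a killing sequence for the subgraph on $Z$. Then no path labeled $w$ ends in $Z$. Put $u=u_{1}we$. We have $u\in U$, and $T\subseteq\Delta(u)$ because $we\in M(T)$.

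Suppose $q\in\Delta(u)\cap\Good$. By~\eqref{eq:split}, there are $s\in\Delta(u_{1}w)$ and $p\in E$ with $s\by{e}p\by{e}q$. Since $e\in M_{\tau}$, the sample graph has edges from $s$ to $p$ and from $p$ to $q$. Thus $s,p\in\Good$. By the choice of $w$ we have $s\in R$, so $s$ and $p$ lie in the same recurrent accepting component $C$.

A closed walk at $p$ through all edges of $C$ gives a word of $M(T)$ that loops at $p$ with an accepting trace. This trace contains $I_{p}$, since for each $t\in I_{p}$, Definition~\ref{def:sample} provides an edge from $p$ to $p$ whose trace contains $t$. Moreover $p\in\Delta(u)$, so $p\notin Y$ by~\eqref{eq:U}. Hence $p\in\Omega_{2}(T)$, a contradiction. Therefore $\Delta(u)\cap\Good=\emptyset$, and $b\in\Delta_{\B}(u)$ by~\eqref{eq:U}.
\end{proof}

\subsection{Upper Bounds}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Let $y$ be the indicator vector of the states that accept $w$. Then $x_{u}\cdot y\in\{0,\ldots,d\}$, and this number is $0$ exactly when $uw\notin L(\A)$. The polynomial
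\[
\pi_{w}(x)=1-\prod_{j=1}^{d}\Bigl(1-\frac{x\cdot y}{j}\Bigr)
\]
has constant term $0$ and involves only variables from $S$. At $x_{u}$ it equals $1$ if $uw\in L(\A)$, and $0$ otherwise. This proves (a).

Let $z_{u}$ be the row vector $(x_{u},1)^{\otimes d}$, of dimension $H=(n+1)^{d}$. A polynomial of degree at most $d$ in $x_{u}$ is a linear function of $z_{u}$. For a letter $\sigma$ we have $z_{u\sigma}=z_{u}Z_{\sigma}$, where $Z_{\sigma}=(A_{\sigma}\oplus1)^{\otimes d}$ and $A_{\sigma}$ is the transition matrix of $\A$.

Let $V_{b}$ be the span of the $z_{u}$ with $b\in\Delta_{\B}(u)$, and let $V_{b}^{j}$ be the span of those with $|u|\le j$. The space $V^{j+1}_{b'}$ is the sum of $V^{j}_{b'}$ and the spaces $V^{j}_{b}Z_{\sigma}$ over all transitions $b\by{\sigma}b'$. So once a step changes none of these spaces, no later step does. Their dimensions sum to at most $mH$, and hence $V_{b}=V_{b}^{mH}$. Applying this to the linear function $1-\pi_{w}$ proves (b).

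For (c), let $c_{u}$ count the paths of $\B$ from an initial state to $b$ labeled $u$, and put
\[
K=\sum_{|u|\le mH}c_{u}\,z_{u}^{\top}z_{u}.
\]
The entries of $K$ are obtained from the first $mH$ powers of $\sum_{\sigma}B_{\sigma}\otimes Z_{\sigma}\otimes Z_{\sigma}$, where $B_{\sigma}$ is the transition matrix of $\B$. Since $K$ is a sum of positive semidefinite matrices, $K\xi=0$ holds exactly when $\xi$ annihilates $V_{b}$. So $\Test(b,S)$ asks whether a linear system of polynomial size in the coefficients of $\pi$ is solvable. This is a comparison of two ranks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Take the exact frame from Lemma~\ref{lem:anchor}, the sample from Lemma~\ref{lem:sample}, and $v$ from Lemma~\ref{lem:generic}(b). With $a=O(d^{3}\lg n)$ anchors,
\[
|v|\le3dn^{7}(n^{3}+m)\cdot2mn^{a+1}=m^{2}n^{O(d^{3}\lg n)} .
\]
The automaton $\B$ accepts $v^{\omega}$ from $b$. Lemma~\ref{lem:anchor} gives a word $u$ with $b\in\Delta_{\B}(u)$ and $uv^{\omega}\notin L(\A)$, and Lemma~\ref{lem:linear}(b) shortens it.

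For the last assertion, guess $u$ and $v$. Membership of $uv^{\omega}$ reduces to Streett or Rabin emptiness, which is decidable in polynomial time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
If containment fails, Lemma~\ref{lem:anchor} gives a plain frame whose test fails. If containment holds, consider any frame and sample examined by the procedure, and take $v$ from Lemma~\ref{lem:generic}(b). Whenever $b\in\Delta_{\B}(u)$, we have $uv^{\omega}\in L(\B)\subseteq L(\A)$. So the test holds by Lemma~\ref{lem:linear}(a).

We turn to space. Trimming a B\"uchi automaton, and checking $d$-ambiguity for fixed $d$, need only NL subroutines. A vertex of a product graph from Lemma~\ref{lem:sample} occupies $O(\lg^{2}N)$ bits. Reachability and distances in these graphs are therefore computable in $\NS$. In particular, plain frames can be recognized.

For each witness in $\Gamma$, choose the lexicographically first shortest nonempty path. Its $i$-th letter can be recomputed whenever it is needed: follow the path with distance queries, storing one vertex and a counter. Consequently, for each $f$ in $\Gamma$, we can decide in $\NS$ whether $s\by{f}q$, and whether some such path visits $F$.

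Inside a component, two edges with the same label and endpoints would contradict Lemma~\ref{lem:basic}(b). So the polynomially many bits just described determine reachability, the components, their acceptance, and the matrices $P_{C}$. As $\rho(P_{C})\le1$, a component is recurrent exactly when $\det(I-P_{C})=0$. Thus $\Good(\Gamma)$ and the test are computed from these bits in deterministic space $O(\lg^{2}N)$. The computation has a constant number of layers, and each layer recomputes its input bits on demand.

Finally, the other two conditions translate to B\"uchi conditions in logarithmic space, preserving the number of accepting runs. For generalized B\"uchi conditions, add the usual deterministic counter. For parity conditions, guess the deciding priority together with the last visit to a more significant priority, or guess that there is no such visit.
\end{proof}

\subsection{Lower Bounds}

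\begin{proof}[Proof of Lemma~\ref{lem:probes}]
We use the powering construction of small-bias spaces~\cite{AGHP92}. Let $L=8r$, and let $\mathbb{K}$ be the field with $2^{20r}$ elements. Identify $a\in\GF_{2}^{r}$ with a polynomial $a(X)$ of degree less than $r$. Choose $\xi\in\mathbb{K}$ and an $\GF_{2}$-linear map $\eta:\mathbb{K}\to\GF_{2}$ independently and uniformly, and put
\[
\lambda_{h,i}(a)=\eta\bigl(\xi^{\,r(L(h-1)+i-1)}\,a(\xi)\bigr).
\]

Fix $a\ne0$ and nonnegative integers $j_{1},\ldots,j_{r}$ with sum $L$. Consider the event that $\lambda_{h,i}(a)=0$ for all $h$ and all $i\le j_{h}$. The $L$ polynomials $X^{r(L(h-1)+i-1)}a(X)$ involved are linearly independent over $\GF_{2}$ and have degree less than $8r^{3}$. Their values at $\xi$ are dependent only if $\xi$ is a root of one of their fewer than $2^{L}$ nonzero sums. This has probability at most $2^{8r}\cdot8r^{3}\cdot2^{-20r}\le2^{-8r}$. If the values are independent, $\eta$ vanishes on all of them with probability $2^{-8r}$.

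There are at most $2^{r}\binom{9r}{r}\le2^{6r}$ such events, and each has probability at most $2^{1-8r}$. So some pair $(\xi,\eta)$ avoids all of them. For this pair and every $a\ne0$, the $r$ sequences of probe values have fewer than $L$ leading zeros in total. Hence every $\ell_{h}(a)$ exists, and their sum is less than $L+r=9r$.

An irreducible polynomial defining $\mathbb{K}$, and then a suitable pair $(\xi,\eta)$, can be found by exhaustive search in space $O(r)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:leader}]
Arrows point only to active rows. We first show that any two active rows $g\ne h$ are joined by an arrow. Let $\alpha$ be the lower limit of $\ell_{h}(\varphi_{g}^{t})$, and $\beta$ that of $\ell_{g}(\varphi_{h}^{t})$, each taken over the times at which the row is nonzero. By symmetry, assume $\beta\le\alpha$. Since $g$ is active, $\ell_{h}(a_{g}^{t})\ge\alpha$ for all large $t$. Also $\ell_{g}(\varphi_{h}^{t})=\beta$ for infinitely many $t$. Thus $g\to h$.

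If no row is active, no claim is true. Otherwise the smallest active row is unblocked, so there is a largest unblocked active row $g$. Its arrows lead to larger active rows, all of which are blocked. Hence $(g,\{h\mid g\to h\})$ is true.

Conversely, let $(g',S)$ be true. Then $g'$ is active and unblocked. Let $h>g'$ be active. If $h\in S$, it is blocked. If $h\notin S$, then $h\to g'$, so it is blocked again. Therefore $g'=g$, which also determines $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Let $\epsilon^{t}=1$ if $\D$ rejects block $t$, and $\epsilon^{t}=0$ otherwise. Arrange the $r^{2}$ bits
\[
\varphi^{t}=(y^{t},\epsilon^{t})+(x^{t+1},0)
\]
as an $r\times r$ matrix. The input is eventually a path exactly when no row is active. By Lemma~\ref{lem:leader}, it suffices to build an unambiguous automaton for each of the at most $r2^{r}$ claims, and to take their disjoint union. Fix a claim $(g,S)$.

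\emph{A deterministic monitor that reads matrices.}
The monitor stores $a_{g}^{t}$, and signals \emph{bad} whenever $g$ sees a row outside $S$. In parallel it repeats the following round, and signals \emph{good} each time a round ends.
\begin{enumerate}
\item Wait until row $g$ is nonzero.
\item For each $h\in S$ in turn, wait until $g$ sees $h$. Row $h$ is nonzero at that time, so store its value. Then, keeping $a_{h}^{t}$ up to date, wait until $h$ sees a smaller row.
\end{enumerate}
The claim is true exactly when there are finitely many bad signals and infinitely many good ones. The monitor stores two rows and a position in the round, so it has $2^{O(r)}$ states. In state $\mu$, its move on $\varphi$ depends only on two rows of $\varphi$ and on the probes made by those two rows. By Lemma~\ref{lem:probes}, the move therefore depends only on $\Lambda_{\mu}\varphi$, for a linear map $\Lambda_{\mu}$ with at most $20r$ output bits.

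\emph{Reading bits.}
Let $\mu^{t}$ be the state of the monitor before $\varphi^{t}$. During block $t$, our automaton runs $\D$ and accumulates $\Lambda_{\mu^{t}}(y^{t},\epsilon^{t})$. At the end of the block it guesses $\Lambda_{\mu^{t}}(x^{t+1},0)$. This determines $\mu^{t+1}$ and the signals. It remembers $\mu^{t}$ and the guess for one more block, and has no transition if the guess proves wrong. This automaton has $|\D|\,2^{O(r)}$ states and exactly one infinite run on every input.

\emph{Acceptance.}
Take two copies of this automaton, and delete the bad transitions from the second. A run may start in either copy, and may pass from the first to the second only along a bad transition. The accepting states are those of the second copy that record a good signal on the transition just taken. An accepting run must change copies at the last bad signal, or start in the second copy if there is none. So there is exactly one accepting run if the claim is true, and none otherwise.

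States have $O(r+\lg|\D|)$ bits, and transitions are computable in that much space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Membership follows from Lemma~\ref{lem:upper}. For hardness, fix a nondeterministic machine with work space $O(\lg^{2}N)$ and an input of length $N$. Consider the graph whose vertices are pairs $(\gamma,i)$, where $\gamma$ is a configuration and $i$ is a binary counter wide enough to count all configurations. It has an edge from $(\gamma,i)$ to $(\gamma',i+1)$ for each step from $\gamma$ to $\gamma'$, unless the counter overflows. It also has a \emph{restart} edge from each accepting $(\gamma,i)$ to the initial configuration with counter $0$. An infinite path must restart infinitely often, so one exists exactly when the machine accepts.

After padding, vertices have $r^{2}-1$ bits with $r=O(\lg N)$. A deterministic automaton $\D$ of polynomial size recognizes the edges. It stores the control states and input head positions, and checks the interleaved work tapes and counters locally. Lemma~\ref{lem:paths} now gives, in logarithmic space, an unambiguous B\"uchi automaton that is universal exactly when the machine rejects.

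Since $\NS$ is closed under complement, universality is hard for it. Universality is a special case of containment and of equivalence. A B\"uchi condition is a special case of each other condition considered.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
(a) Given a 3-CNF formula with $\nu$ variables, take as vertices the pairs of an assignment and a clause index. If the assignment satisfies the indexed clause, there is an edge that keeps the assignment and advances the index cyclically. An infinite path exists exactly when the formula is satisfiable. Here $\D$ has size polynomial in $\nu$, and $r=O(\sqrt{\nu})$. Lemma~\ref{lem:paths} produces an instance of size $N=2^{O(\sqrt{\nu})}$ in time $2^{O(\sqrt{\nu})}$. A universality test running in time $N^{o(\lg N)}$ would solve 3-SAT in time $2^{o(\nu)}$.

(b) Use the graph with edges $x\to x+1\bmod2^{\ell}$, for which $\D$ has constant size. The resulting automaton has at most $n=2^{O(r)}$ states and is not universal. If it rejects $uv^{\omega}$, then for large $t$ we have both $x^{t+|v|}=x^{t}$ and $x^{t+|v|}=x^{t}+|v|\bmod2^{\ell}$. Hence $|v|\ge2^{r^{2}-1}=n^{\Omega(\lg n)}$.
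\end{proof}

\subsection{Visibly Pushdown Automata}

A finite word is \emph{well-matched} if its calls and returns are balanced like parentheses. A \emph{summary} of a well-matched word $w$ is a triple $(p,\beta,q)$ such that some path reads $w$ from $p$ to $q$, where the bit $\beta$ tells whether that path visits an accepting state.

We use two standard algorithms~\cite{AM04,BEM97}. B\"uchi emptiness of pushdown automata is decidable in polynomial time. The summaries that occur can be found in polynomial time, by closing under $(w,w')\mapsto ww'$ and $w\mapsto\mathsf{c}w\mathsf{r}$ for calls $\mathsf{c}$ and returns $\mathsf{r}$. This closure also gives a witness word for each summary, as a straight-line program in the two operations. The summaries of any automaton on such a word can be computed bottom-up.

\begin{proof}[Proof of Theorem~\ref{thm:vpa}: upper bound]
A \emph{factor} is a single letter, or a word $\mathsf{c}w\mathsf{r}$ with $w$ well-matched. Every $\omega$-word has a unique factorization in which the single calls and single returns are exactly its unmatched ones. A sequence of factors arises in this way if and only if no single return comes later than a single call.

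Define a finite-state B\"uchi automaton $\hat\A$ whose letters are factors. It stores a state of $\A$, a bit telling whether an accepting state was visited on the last factor, and a bit telling whether a single call has been read. On a well-matched factor it follows a summary. On a single call it discards the pushed symbol. On a single return, which is allowed only before all single calls, it follows an empty-stack transition. Its accepting states are those whose first bit is set. Both bits are initially unset.

Then $\hat\A$ accepts exactly the factorizations of the words of $L(\A)$. Distinct accepting runs of $\hat\A$ lift to distinct accepting runs of $\A$, so $\hat\A$ is $d$-ambiguous. Trim it, and define $\hat\B$ in the same way. Factors induce only finitely many pairs of transition relations, so Procedure~\ref{pro:main} is correct for $\hat\A$ and $\hat\B$. It remains to run it without listing the alphabet.

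\emph{Samples.}
The edges of a product graph in Lemma~\ref{lem:sample} are obtained from the summaries of a product of $O(\lg N)$ visibly pushdown automata, with one bit $\beta$ per copy. They can be found, with straight-line programs for their labels, in time $N^{O(\lg N)}$. Evaluating these programs in $\hat\A$ gives the transition relations of the factors used. Hence the samples and the sets $\Good(\Gamma)$ are computable in time $N^{O(\lg N)}$.

\emph{Tests.}
We find polynomially many factors that generate the same spaces $V_{b}$ as the whole alphabet, in the notation of the proof of Lemma~\ref{lem:linear}.

Call a pair $(p,q)$ \emph{useful} if some accepting run of $\A$ reads a well-matched word from $p$ to $q$. This is a pushdown emptiness question. Any other well-matched path from $p$ to $q$ can be substituted into that run. So a useful pair is joined by at most $d$ paths on any given well-matched word, and every well-matched subpath of such a path again joins a useful pair.

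For well-matched $w$, let $\kappa(w)$ list, for each useful $(p,q)$ and each $\beta$, the number of paths on $w$ with summary $(p,\beta,q)$, followed by an entry $1$. Its entries are at most $d$. By the previous paragraph, $\kappa(ww')$ is bilinear in $\kappa(w)$ and $\kappa(w')$, and $\kappa(\mathsf{c}w\mathsf{r})$ is linear in $\kappa(w)$. The same then holds for $\tilde\kappa(w)=\kappa(w)^{\otimes d^{2}}$.

For each summary $\sigma$ of $\B$, maintain a list of words having that summary. The first candidates are the empty word and the internal letters. Further candidates arise by applying the two operations to listed words and their summaries. Add a candidate to the list of $\sigma$ if its vector $\tilde\kappa$ is outside the span of that list. The dimension is polynomial and the entries are bounded, so this takes polynomial time. By linearity and induction on words, the final list of $\sigma$ spans $\tilde\kappa(w)$ for every $w$ with summary $\sigma$.

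Consider the transition matrix of the trimmed $\hat\A$ on a factor $\mathsf{c}w\mathsf{r}$. Each entry either is identically zero, or tells whether one fixed entry of $\kappa(\mathsf{c}w\mathsf{r})$ is positive. On $\{0,\ldots,d\}$, positivity is a polynomial of degree at most $d$. Hence $Z_{\mathsf{c}w\mathsf{r}}$ is a linear function of $\tilde\kappa(w)$. If $\hat\B$ has a transition on $\mathsf{c}w\mathsf{r}$ that uses the summary $\sigma$ of $w$, it has the same transition on $\mathsf{c}w'\mathsf{r}$ for each $w'$ in the list of $\sigma$. So the single letters and the factors $\mathsf{c}w'\mathsf{r}$ with $w'$ listed generate all the spaces $V_{b}$. Each test therefore takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vpa}: lower bound]
Fix an alternating machine with work space $O(\lg^{2}N)$. Assume that each universal configuration has a first and a second transition, and that accepting configurations have none. A transition $\theta$ records the old state and the symbols read. Hence, if $\gamma\vdash_{\theta}\gamma'$, then $\theta$ and $\gamma'$ determine $\gamma$.

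We define a pushdown graph that traverses computation trees. Its vertices are triples $(\gamma,i,\mathit{mode})$, where $i$ is a counter as in the proof of Theorem~\ref{thm:complete}, and the modes are ordered $\mathit{down}<\mathit{mid}<\mathit{up}$. For each step $\gamma\vdash_{\theta}\gamma'$ and each $i$ below the counter limit, there are edges
\[
(\gamma,i,\alpha)\by{\text{push }\theta}(\gamma',i+1,\mathit{down})
\qquad\text{and}\qquad
(\gamma',i+1,\mathit{up})\by{\text{pop }\theta}(\gamma,i,\alpha').
\]
Here $(\alpha,\alpha')$ is $(\mathit{down},\mathit{up})$ for an existential step, $(\mathit{down},\mathit{mid})$ for a first universal step, and $(\mathit{mid},\mathit{up})$ for a second universal step. Two further kinds of edge leave the stack alone. If $\gamma$ is accepting, then $(\gamma,i,\mathit{down})$ leads to $(\gamma,i,\mathit{up})$. Every $(\gamma,0,\mathit{up})$ has a restart edge to $(\gamma_{0},0,\mathit{down})$, where $\gamma_{0}$ is initial.

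The counter changes exactly as the stack height does. By induction on nesting, a path that pushes at level $i$ and later returns to level $i$ returns to the same configuration in a later mode. Suppose an infinite path, from any vertex and any stack, restarts only finitely often. At the least level that it visits infinitely often, the mode would increase forever, which is impossible. Between two consecutive restarts, a path traverses an accepting computation tree from $\gamma_{0}$. Conversely, if the machine accepts, it has an accepting tree whose depth fits the counter, and this tree can be traversed repeatedly. So an infinite path exists exactly when the machine accepts.

Use the internal letters $0$ and $1$, and a call and a return for each $\theta$. A block now has $2\ell+1$ letters: one naming the stack action, with $0$ for none, followed by the interleaved pair $(x,y)$. A deterministic visibly pushdown checker of polynomial size pushes $\theta$ on every call for $\theta$. It sets $\epsilon^{t}=1$ if block $t$ is malformed, is not an edge, or has a return that does not pop the symbol it names. Misplaced letters count as $0$ in $x^{t}$ and $y^{t}$.

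The proof of Lemma~\ref{lem:paths} needs only that $\epsilon^{t}$ is computed deterministically by the end of block $t$. So it applies with this checker in place of $\D$. It yields, in logarithmic space, an unambiguous visibly pushdown B\"uchi automaton that is universal exactly when the machine rejects. Since $\QP$ is closed under complement, universality is hard for it.

Finally, by the time hierarchy theorem, some language in $\QP$ is not decidable in time $O(N^{\lg N})$. Its reduction produces instances of size at most $N^{c}$ for a constant $c$. Hence universality is not decidable in time $O(N^{\varepsilon\lg N})$ for $\varepsilon=1/(2c^{2})$.
\end{proof}

\end{document}
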